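# $K_4$ is the only forbidden subgraph of common graphs, and recognising them is NP-hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jagger, Šťovíček and Thomason proved in 1996 that no common graph contains $K_4$. We prove the converse. Every $K_4$-free graph of maximum degree at least 3 becomes common when one vertex of maximum degree is cloned often enough. This settles two conjectures of Behague, Morrison and Noel, and proves the apex conjecture of Grzesik, Lee, Lidický and Volec whenever the number of apices is large. We also show that deciding commonality is NP-hard, even for connected planar graphs of bounded degree. Finally, for any number of colours, we construct common graphs with any chromatic number and arbitrarily large girth and connectivity, answering a question of Ko and Lee.

## 1. Introduction

A graph $H$ is *$q$-common* if the uniformly random $q$-edge-colouring of a large complete graph asymptotically minimises the number of monochromatic copies of $H$. It is *common* if it is 2-common. The central problem of the area is to classify common graphs.

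### Previous results

No common graph contains $K_4$ [JST]. For $q\ge3$, no $q$-common graph contains a triangle [CY, JST].

Let $G^{+a}$ be obtained from $G$ by adding $a$ independent vertices, each joined to all of $G$. Grzesik, Lee, Lidický and Volec [GLLV] conjectured that $G^{+a}$ is common whenever $G$ is connected and has the Sidorenko property. This is known for $a=1$ [Si], for $v(G)\le5$ and for even cycles with $a=2$ [GLLV], and for trees [KKL, Ch].

Král', Volec and Wei [KVW] constructed connected $q$-common graphs of every chromatic number. They showed that every graph of girth at least 50 is an induced subgraph of a connected common graph. Ko and Lee [KL] obtained highly connected common graphs of large chromatic number. These examples contain 4-cycles, and Ko and Lee asked whether girth, chromatic number and connectivity can all be large [KL, Question 3.1].

Behague, Morrison and Noel [BMN, Conjectures 7.1 and 7.2] conjectured that every $K_4$-free graph is an induced subgraph of a connected common graph, and that every non-empty $K_4$-free graph has a common blow-up. The second statement was known for bipartite graphs [CL].

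### New results

Let $F_{u,a}$ be obtained from $F$ by replacing the vertex $u$ with $a$ pairwise non-adjacent copies of itself.

**Theorem A.** *Let $F$ be a $K_4$-free graph of maximum degree at least 3, and let $u$ be a vertex of maximum degree. Then $F_{u,a}$ is common for all sufficiently large $a$.*

**Corollary.**

1. *For a graph $F$ with at least one edge, the following are equivalent: $F$ is $K_4$-free; $F$ is a subgraph of a common graph; $F$ is an induced subgraph of a connected common graph; some (not necessarily balanced) blow-up of $F$ is common.*
2. *$G^{+a}$ is common for all large $a$ if and only if $G$ is triangle-free. In particular, $K_{r,s,t}$ is common for $t\ge t_0(r,s)$.*

*Proof.* Necessity is [JST]. For part 1, first blow up $F$ so that its maximum degree is at least 3. To obtain a connected graph, begin by adding a vertex joined to one vertex of each component. For part 2, apply Theorem A to the apex of $G^{+1}$. The cases $v(G)\le2$ give $K_{1,a}$, $K_{2,a}$ and $K_{1,1,a}$, which are known to be common [Si, GLLV]. ∎

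The next theorem shows that common graphs have no efficiently checkable classification unless P = NP. A *bead* is a 4-cycle with pendant edges at two opposite vertices. Let $F[N]$ be obtained by chaining $N$ beads leaf to leaf and identifying one end of the chain with any vertex of $F$.

**Theorem B.** *For every $\Delta$ there is $C_\Delta$ such that, if $F$ has maximum degree at most $\Delta$ and $N\ge C_\Delta v(F)$, then $F[N]$ is common if and only if $F$ is 3-colourable. Consequently, deciding commonality is NP-hard, even for connected planar graphs of maximum degree at most 5.*

I know of no earlier hardness result for this problem.

**Theorem C.** *Let $q,k\ge2$ and let $g\ge4$ be even. Suppose that $F$ has girth at least $g$, or that $q=2$, $g=4$ and $F$ is $K_4$-free. Then $F$ is an induced subgraph of a $k$-connected $q$-common graph $H$ such that $\chi(H)=\max\{2,\chi(F)\}$ and every cycle of $H$ shorter than $g$ lies in $F$.*

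Applied to Erdős's graphs of large girth and chromatic number [Er], this answers the question of Ko and Lee for every number of colours. It also shows that, for $q\ge3$, the subgraphs of $q$-common graphs are exactly the triangle-free graphs.

The apex conjecture for all $a$ is not settled here. As in [KNNVW, KVW], our proofs treat nearly quasirandom colourings separately from the rest.

## 2. Notation

A *kernel* is a bounded symmetric measurable function $U$ on $[0,1]^2$, also viewed as an operator on $L^2$. We write $\|U\|$ for its operator norm, $\|\cdot\|_s$ for the $L^s$ norm, and
$$p(U)=\int U,\qquad t(H,U)=\int\prod_{ij\in E(H)}U(x_i,x_j).$$
If $|U|\le M$, then $\|U\|_\square\le\|U\|\le(4M^3\|U\|_\square)^{1/4}$. We use the counting lemma, the regularity lemma and compactness in the cut distance, as in [Lo2].

A *$q$-colouring* is a tuple of nonnegative kernels with $W_1+\dots+W_q=q$. With this normalisation, $H$ is $q$-common if and only if $\sum_c t(H,W_c)\ge q$ for every $q$-colouring.

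For a kernel $U$, put $\psi_j(y_1,\dots,y_j)=\int\prod_iU(x,y_i)\,dx$. Both sides of
$$\|\psi_j\|_2^2=\int\psi_2^{\,j}\tag{1}$$
equal $t(K_{2,j},U)$. Suppose $|U|\le1$ and $J$ has $s$ pairwise non-adjacent vertices of degrees $d_1,\dots,d_s\ge1$. Integrating these vertices first and applying Hölder's inequality gives
$$|t(J,U)|\le\prod_{i=1}^s\|\psi_{d_i}\|_s.\tag{2}$$

## 3. Proof of Theorem A

We need a theorem of Conlon, Fox and Wigderson [CFW, Theorem 1.3]. For $\Delta\ge2$ and $0<\theta<1/2$ there is $c>0$ with the following property: for large $n$, every 2-colouring of $K_n$ that is not $\theta$-quasirandom has a monochromatic $K_\Delta$ with at least $(2^{-\Delta}+c)n$ extensions to a monochromatic $K_{\Delta+1}$. Here $\theta$-quasirandom means that the number of blue edges between any disjoint sets $X,Y$ is within $\theta n^2$ of $|X||Y|/2$.

**Lemma 1.** *Let $\Delta\ge2$. Every 2-colouring other than $(1,1)$ has a colour $W$ for which the tuples $(y_1,\dots,y_\Delta)$ satisfying*
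$$\prod_{i<j}W(y_i,y_j)>0\quad\text{and}\quad\int\prod_iW(x,y_i)\,dx>1$$
*form a set of positive measure.*

*Proof.* Suppose not, and sample a random colouring of $K_n$ from the given one. By Chernoff's bound, with high probability every monochromatic $K_\Delta$ has at most $(2^{-\Delta}+o(1))n$ extensions. The samples are therefore $o(1)$-quasirandom, so their limit is $(1,1)$. ∎

Let $G=F-u$, $S=N(u)$ and $\Delta=|S|\ge3$. Since $F$ is $K_4$-free, $S$ contains two non-adjacent vertices, which we call 1 and 2. For a colouring $W_\pm=1\pm U$, put
$$W_\pm^G(y)=\prod_{ij\in E(G)}W_\pm(y_i,y_j),\qquad z_\pm(y)=\int\prod_{i\in S}W_\pm(x,y_i)\,dx-1 .$$
Define
$$\mathcal E[f(z)]=\tfrac12\sum_\pm\int W_\pm^G\,f(z_\pm),\qquad m(a)=\mathcal E[(1+z)^a].$$
We must show that $m(a)\ge1$ for all $U$ when $a$ is large.

Set
$$\lambda=\|U\|,\quad \pi=\|\psi_1\|_2^2,\quad\sigma=\|\psi_2\|_2^2,\quad\rho=\pi+\sigma,\quad\kappa=\|\psi_1\|_3^3+\|\psi_2\|_3^3 .$$
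By (1), $\|\psi_j\|_2^2\le\sigma$ for $j\ge2$, and $\|\psi_j\|_2^2\le\kappa$ for $j\ge3$. Hence $\|\psi_j\|_3^3\le\kappa$ for all $j\ge1$. Each $z_\pm$ is a signed sum of boundedly many functions $\psi_j$, so $\mathcal E|z|^3=O(\kappa)$.

The numbers $m(0)-1$ and $m(1)-1$ are sums of $t(J,U)$ over subgraphs $J$ of $F$ with a positive even number of edges and no isolated vertices. No such $J$ is complete, because $F$ is $K_4$-free. So (2) gives
$$|m(0)-1|,\ |m(1)-1|\le C\rho,\qquad C=2^{e(F)}.$$

Suppose the theorem fails. Then there are $a_n\to\infty$ and $U=U_n\neq0$ with $m(a_n)<1$. All asymptotic notation in this section refers to $n\to\infty$. Since $m$ is convex, for each fixed $a\ge3$ and all large $n$ we have $m(a)\le\max\{1,m(0)\}$. Hence
$$\mathcal E[(1+z)^a-1-az]=m(a)-m(0)-a(m(1)-m(0))\le4Ca\rho.\tag{3}$$

**Step 1: $\lambda\to0$.** Otherwise a subsequence converges to a colouring other than $(1,1)$. In this limit $m(a)$ is bounded in $a$, so $z_\pm\le0$ almost everywhere on $\{W_\pm^G>0\}$.

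By Lemma 1, for one colour $W$ there is a set $\Omega$ of positive measure consisting of tuples $(y_i)_{i\in S\cup\{u\}}$ on which $W$ is positive for every pair and $z>0$. Give the vertices of $S\cup\{u\}$ distinct colours, and extend greedily to a proper $(\Delta+1)$-colouring of $F$. This is possible because $\Delta$ is the maximum degree.

Consider the tuples $(y_i)_{i\in V(F)}$ such that every transversal of the colour classes lies in $\Omega$. Applying Jensen's inequality once for each class shows that they form a set of positive measure. They all satisfy $W^G>0$ and $z>0$, a contradiction.

**Step 2: $\kappa=o(\rho)$.** For $z\ge-1$ we have $(1+z)^a-1-az\ge\binom a2\max(z,0)^2$. Since $a$ is arbitrary, (3) gives
$$\mathcal E[\max(z,0)^2]=o(\rho).\tag{4}$$

Fix $\eta>0$, and fix $y_1,y_2$ with $\psi_2(y_1,y_2)\ge\eta$. The two codegrees $\int W_\pm(x,y_1)W_\pm(x,y_2)\,dx$ have average $1+\psi_2(y_1,y_2)$. So one colour $W$ has codegree $\theta\ge1+\eta$. As $W\le2$, both $y_1$ and $y_2$ have degree at least $1/2$ in $W$.

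Now integrate over all the other variables. Each edge not meeting $\{1,2\}$ can be replaced by 1 with an error $O(\lambda)$. Thus
$$\int W^G=P+O(\lambda),\qquad\int W^G(1+z)=P\theta+O(\lambda),$$
where $P\ge2^{-v(F)}$ is a product of powers of $\theta$ and of the two degrees. By Cauchy–Schwarz, $\int W^G\max(z,0)^2\ge c_F\eta^2$ for large $n$, with $c_F>0$. So by (4), the set $\{\psi_2\ge\eta\}$ has measure $o(\rho)$. The same argument with only $y_1$ fixed shows that $\{|\psi_1|\ge\eta\}$ has measure $o(\rho)$.

By (1), $\int\psi_2^3\ge0$. Therefore
$$\kappa\le\int|\psi_1|^3+2\int\max(\psi_2,0)^3\le2\eta\rho+o(\rho).$$
As $\eta$ was arbitrary, $\kappa=o(\rho)$.

**Step 3: a contradiction.** For $z\ge-1$, Taylor's formula gives $(1+z)^a-1-az\ge\binom a2z^2-\binom a3|z|^3$. With (3) and Step 2, this yields $\mathcal E[z^2]=o(\rho)$. By Cauchy–Schwarz,
$$\int W_+^Gz_+\,\psi_2(y_1,y_2)=o(\rho),\qquad\int W_+^Gz_+\,\psi_1(y_1)=o(\rho).\tag{5}$$

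The first integral expands as a sum of terms $t(J,U)$. Each $J$ consists of a subgraph of $G$, a vertex $x$ joined to a nonempty subset of $S$, and a vertex $x'$ joined exactly to 1 and 2. Discard isolated vertices, and put $Q=V(J)\setminus\{x',1,2\}$.

- If $Q$ has two non-adjacent vertices, then $|t(J,U)|\le\kappa$ by (2).
- If $Q$ has a vertex of degree at least 3 in $J$, then $|t(J,U)|\le\sqrt{\kappa\sigma}$.
- If vertex 1 is a leaf, integrating it and $x'$ produces $(U\psi_1)(y_2)$, whose $L^2$ norm is at most $\lambda\sqrt\pi$. Integrating $x$ as well gives $|t(J,U)|\le\lambda\rho$. The same holds if vertex 2 is a leaf.
- Otherwise $Q$ is a clique of vertices of degree at most 2, and both 1 and 2 have neighbours in $Q$. So $J$ is $C_4$ or $C_5$.

Now $|t(C_5,U)|\le\lambda\sigma$, and $C_4$ occurs exactly once and contributes $\sigma$. Hence $\sigma=o(\rho)$.

In the second integral of (5), $x'$ is joined only to vertex 1. If a vertex other than 1 has degree at least 2, then $|t(J,U)|\le\sqrt{\pi\sigma}=o(\rho)$. Otherwise $J$ is a star with $j\ge1$ edges together with $i$ isolated edges, where $i+j\ge2$. Then $t(J,U)=(\int\psi_1^j)(\int\psi_1)^i$. This has absolute value at most $\kappa$ if $i+j\ge3$, and is nonnegative if $i+j=2$. The path $x1x'$ contributes $\pi$, so $\pi=o(\rho)$.

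Thus $\rho=\pi+\sigma=o(\rho)$, which is impossible since $\rho>0$. ∎

## 4. Two tools for graphs of bounded degree

### 4.1 Nearly quasirandom colourings

We prove a version of Lovász's local Sidorenko theorem [Lo1] in which the size of the neighbourhood does not depend on $v(H)$. The method is an inductive cluster expansion in the style of Dobrushin [Do].

Fix an even $g\ge4$. For $X\subseteq V(H)$, call $(H,X)$ *admissible* if both of the following hold.

- Either $H$ has girth at least $g$, or $g=4$, $H$ is $K_4$-free and all its triangles lie inside $X$.
- Distinct $g$-cycles of $H-X$ are vertex-disjoint and are joined by no edge.

Let $N$ be the number of $g$-cycles in $H-X$, and let $c_3$ be the number of triangles in $H$. For a kernel $U$, put
$$\lambda=\|U\|,\quad\pi=\|\psi_1\|_2^2,\quad\sigma=\operatorname{tr}U^g,\quad\tau=\operatorname{tr}U^3,\quad\rho=\pi+\sigma.$$

**Lemma 2.** *For all $\Delta$, $g$ and $M\ge1$ there is $C$ with the following property. Let $(H,X)$ be admissible with maximum degree at most $\Delta$. If $\int U=0$, $-1\le U\le M$ and $\lambda\le1/C$, then*
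$$\log t(H,1+U)\ge c_3\tau+\big(N-C|X|-C\lambda v(H)\big)\rho .$$

*Proof.* Implied constants depend only on $\Delta,g,M$. Let $J$ range over the connected subgraphs of $H$ with at least one edge, and put $w(J)=t(J,U)$. Note that $w(K_2)=0$. For $J\ne K_2,K_3$ with $e$ edges, we claim
$$|w(J)|\le M^e\rho\,\lambda^{\max\{0,\ e/(2\Delta^2)-g\}}.\tag{6}$$
If also $J$ avoids $X$ and is neither a star nor a $g$-cycle, we claim
$$|w(J)|\le M^e\rho\,\lambda.\tag{7}$$

For $Y\subseteq V(J)$, let $I_Y$ be the integral, over the variables in $Y$, of the product over the $e_Y$ edges of $J$ that meet $Y$. Below, the $D_i$ are multiplication operators that account for the edges leaving $Y$. At least one of the following choices of $Y$ is available.

(i) $Y$ is an induced cycle of $J$ of length $\ell\ge g$. Then $I_Y=\operatorname{tr}(D_1U\cdots D_\ell U)$. Hölder's inequality for Schatten norms gives $|I_Y|\le M^{e_Y}\lambda^{\ell-g}\sigma$.

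(ii) $J$ is a tree and $Y$ is a longest path, with $\ell\ge2$ edges. Then $I_Y=\langle\psi_1,D_1U\cdots UD_{\ell-1}\psi_1\rangle$, so $|I_Y|\le M^{e_Y}\lambda^{\ell-2}\pi$.

(iii) $J$ contains a triangle, so $g=4$ and $J$ is not complete. Let $Y$ consist of two non-adjacent vertices. By Cauchy–Schwarz and (1), $\int|I_Y|\le M^{e_Y}\rho$.

At most $\Delta^2|Y|$ edges of $J$ meet the closed neighbourhood of $Y$. Greedily choose an induced matching $\mathcal M$ of $J$ outside this neighbourhood, with $|\mathcal M|+|Y|\ge e/(2\Delta^2)$. When all other variables are fixed, the integrals over $Y$ and over the edges of $\mathcal M$ separate. Hence
$$|w(J)|\le M^{e-e_Y}\lambda^{|\mathcal M|}\int|I_Y|,$$
which proves (6).

This also proves (7) when $J$ is a tree other than a star, or has an induced cycle longer than $g$. It does so too when $J$ has two $g$-cycles, since then $\mathcal M$ can be taken nonempty.

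In the remaining case $J$ has exactly one induced cycle, so it is a $g$-cycle with pendant trees. Let $D_i$ be multiplication by the rooted density $f_i$ of the $i$th tree. We may assume that the first tree has $e_1\ge1$ edges. Then $\|f_1\|_2\le M^{e_1-1}\sqrt\pi$, and in Hilbert–Schmidt norms
$$|w(J)|\le\|UD_1U\|_{HS}\,\|D_2UD_3\cdots UD_g\|_{HS}\le M^e\lambda\sqrt\pi\,(\operatorname{tr}U^{2g-4})^{1/2}\le M^e\lambda\rho .$$
This completes the proof of (7).

Put $\theta_v=\sum_{J\ni v}4^{v(J)}|w(J)|$ and $\theta=\max_v\theta_v$. Each vertex lies in at most $\Delta^{2e}$ connected subgraphs with $e$ edges. So for small $\lambda$, (6) gives $\theta_v=O(\rho)$ if $v$ lies in no triangle, and $\theta_v=O(\rho+|\tau|)$ otherwise. We have $\rho+|\tau|=O(\lambda)$, and $\tau^2\le M^2\sigma$ when $g=4$. Hence we may assume $\theta\le1/2$, and
$$\theta\sum_v\theta_v=O\big((\lambda v(H)+|X|)\rho\big).\tag{8}$$

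For $S\subseteq V(H)$, let $Z(S)$ be the density in $1+U$ of the subgraph induced by $S$. Expand the product over its edges, and group the terms by the component containing a vertex $v\in S$. This gives
$$Z(S)=Z(S-v)+\sum_{J:\,v\in V(J)\subseteq S}w(J)\,Z(S\setminus V(J)).$$
By induction on $|S|$, we have $Z(S)>0$ and $|Z(S)/Z(S-v)-1|\le\theta_v$. Indeed, $Z(S\setminus V(J))/Z(S-v)$ is a product of $v(J)-1$ reciprocals of earlier ratios. It is therefore at most $2^{v(J)}$, and it differs from 1 by at most $4^{v(J)}\theta$. Consequently
$$\log\frac{Z(S)}{Z(S-v)}=\sum_{J:\,v\in V(J)\subseteq S}w(J)+O(\theta\theta_v).$$
Removing the vertices one at a time shows that $\log t(H,1+U)=\sum_Jw(J)$, up to an error of order (8).

In this sum the triangles contribute $c_3\tau$, and the $g$-cycles of $H-X$ contribute $N\sigma$. Since $\psi_1\ge-1$ and $\int\psi_1=0$, the stars centred at a vertex of degree $d\ge2$ contribute
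$$\int(1+\psi_1)^d-1\ge\int(1+\psi_1)(1+(d-1)\psi_1)-1\ge\pi .$$
There are at least $N$ such vertices. By (6) and (7), all remaining terms total $O((|X|+\lambda v(H))\rho)$. ∎

**Corollary 3.** *For all $q,\Delta,g$ and $\gamma>0$ there are $C_0,\lambda_0>0$ with the following property. Let $(H,X)$ be admissible with maximum degree at most $\Delta$, and suppose $N\ge\gamma v(H)$ and $N\ge C_0(|X|+1)$.*

*(a) If $0\le W\le q$, $\|W-1\|\le\lambda_0$ and $p=p(W)$, then*
$$\log t(H,W)\ge e(H)\log p+\tfrac N2\|W/p-1\|^g-c_3 .$$

*(b) If $q=2$ or $c_3=0$, then $\sum_ct(H,W_c)\ge q$ for every $q$-colouring with $\max_c\|W_c-1\|\le\lambda_0$.*

*Proof.* Write $e=e(H)$. Lemma 2 with $U=W/p-1$ gives
$$\log t(H,W)\ge e\log p+c_3\tau+N\rho/2.\tag{9}$$
This implies (a). When $c_3=0$, it also implies (b), by convexity of $p^e$.

Now let $q=2$ and $g=4$. Write $W_\pm=1\pm(\delta+U)$ with $\int U=0$, let $\tau$ and $\rho$ refer to this $U$, and put $x=e\delta+c_3\tau$. For small $\lambda_0$, (9) gives
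$$\log t(H,W_\pm)\ge\pm x-e\delta^2-4c_3|\delta\tau|+\frac{N\rho}4\ge\pm x-\frac{4x^2}e-\frac{8c_3^2\tau^2}e+\frac{N\rho}4 .$$
We have $c_3\le\Delta^2|X|$, $\tau^2\le4\rho$ and $e\ge N\ge C_0(|X|+1)$. So the last two terms have a nonnegative sum when $C_0$ is large. We may also assume $e\ge12$ and $|x|\le e/12$. Then $4x^2/e\le\frac13\min(x^2,|x|)\le\log\cosh x$, and
$$t(H,W_+)+t(H,W_-)\ge2\cosh(x)\exp(-4x^2/e)\ge2.\qquad∎$$

### 4.2 Reduction to finitely many kernels

A *matrix kernel* is a nonnegative kernel that is constant on the cells of a partition of $[0,1]$ into $T$ equal intervals. Its support is a graph on the $T$ parts, with loops allowed. A *component* of a matrix kernel is its restriction to a connected component of the support, extended by zero. A component $L$ is *$r$-rich* if $t(K_r,L)>0$.

An $r$-rich component with $r\ge3$ is not bipartite. So any two of its parts are joined by walks of every length at least $2T$.

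The next lemma is a weighted form of the greedy embedding argument of [CRST].

**Lemma 4.** *For all $q,\Delta$ and $\varepsilon>0$ there is a finite set $\mathcal L(q,\Delta,\varepsilon)$ of matrix kernels with the following property. For every $q$-colouring, after a measure-preserving relabelling, there are $L_1,\dots,L_q$ in this set, on a common partition, such that*
$$\sum_cL_c\le q,\qquad\|W_c-L_c\|\le\varepsilon,\qquad t(H,W_c)\ge t(H,L_c)$$
*for every $c$ and every graph $H$ of maximum degree at most $\Delta$.*

*Proof.* Choose $\xi>0$ small in terms of $q$ and $\varepsilon$, and put $\eta=\xi^{2\Delta+2}/\Delta$. The regularity lemma gives a partition into a bounded number $T$ of equal parts such that all but $\eta T^2$ cells are *regular*. This means that on the rescaled cell each $W_c/q$ is within $\eta$ of its mean $p$ in the cut norm.

On a regular cell, let $L_c/q$ be $\max(p-2\xi,0)$, rounded down to a multiple of $\xi$. Elsewhere let $L_c=0$. Only the last inequality needs proof.

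Fix $c$, and fix a map $\varphi$ from $V(H)$ to the parts that sends every edge to a cell where $L_c>0$. Write $p_e$ for the mean on the cell of the edge $e$. Place the vertices one at a time. For an unplaced vertex $v$, let $f_v(x)$ be the product of $W_c(x_{v'},x)/q$ over its placed neighbours $v'$. Let $\bar f_v$ be the mean of $f_v$ on the part $\varphi(v)$.

When placing $v$, allow only those positions that multiply $\bar f_{v'}$ by at least $p_{vv'}-\xi$ for each unplaced neighbour $v'$. All the means then stay at least $\xi^\Delta$. By regularity, the forbidden positions have relative measure at most $\Delta\eta\xi^{-\Delta-1}\le\xi\bar f_v$. Discarding them costs a factor of at most $1-\xi$, and only when $v$ has an unplaced neighbour.

So $\varphi$ contributes at least
$$T^{-v(H)}\prod_eq(1-\xi)(p_e-\xi)\ge T^{-v(H)}\prod_eq(p_e-2\xi)$$
to $t(H,W_c)$. Sum over $\varphi$. ∎

## 5. Proof of Theorem B

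Let $H=F[N]$. Suppose first that $F$ is not 3-colourable. Let $W_1$ be twice the indicator of the balanced complete tripartite graph, and let $W_2=2-W_1$. Each bead adds six edges and five vertices. So for $N\ge e(F)$,
$$t(H,W_1)=0,\qquad t(H,W_2)\le2^{e(F)}(2^6/3^5)^N<2 .$$
Thus $H$ is not common.

Now suppose that $F$ is 3-colourable. Then $(H,V(F))$ is admissible for $g=4$, and $N\ge v(H)/6$. Corollary 3(b) deals with all colourings with $\|W_1-1\|\le\lambda_0$, where $\lambda_0$ depends only on $\Delta$. So assume $\|W_1-1\|\ge\lambda_0$ and, by symmetry, $p=p(W_1)\ge1$.

Let $J_0$ be the bead, and form $\psi_1,\psi_2$ from $W_1$. By Cauchy–Schwarz,
$$t(J_0,W_1)=\int\psi_1(x)\psi_2(x,y)^2\psi_1(y)\ge p^{-2}\|W_1\psi_1\|_2^4\ge p^{-2}\|\psi_1\|_2^8\ge p^6 .$$
Equality throughout forces $\psi_1\equiv p$ and $\psi_2\equiv p^2$, and hence $W_1\equiv p$. By compactness, $t(J_0,W_1)\ge1+3\beta$ for some $\beta=\beta(\lambda_0)>0$. Apply Lemma 4 with $\varepsilon$ small in terms of $\beta$, so that $t(J_0,L_1)\ge1+2\beta$.

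Let $P_L(x,y)$ be the density in $L$ of a bead whose leaves are fixed at $x$ and $y$.

**Claim.** *Some 3-rich component $L$ of $L_1$ or $L_2$ has $\|P_L\|\ge1+\beta$.*

The operator $P_{L_1}$ is a direct sum over the components of $L_1$, and $\|P_{L_1}\|\ge t(J_0,L_1)$. So some component $L'$ has $\|P_{L'}\|\ge1+2\beta$. Suppose it is not 3-rich.

Let $S$ be a largest neighbourhood $\{y:L'(x,y)>0\}$, and let $\mu$ be its measure. The row integrals of $P_{L'}$ are at most $2^6\mu^5$, so $2^6\mu^5\ge1+2\beta$. Also $L_1=0$ on $S\times S$, so $\int_{S\times S}(2-L_2)\le2\varepsilon$.

Let $S'$ consist of the points of $S$ whose $L_2$-neighbourhood covers more than half of $S$. Then $|S\setminus S'|=O(\varepsilon)$, and $S'$ spans an edge of $L_2$. Any two points of $S'$ have a common neighbour, so $S'$ lies in a single 3-rich component $L$ of $L_2$. Testing on the indicator of $S'$ gives $\|P_L\|\ge2^6\mu^5-O(\varepsilon)\ge1+\beta$. This proves the claim.

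The kernel $L$, with $T$ parts say, belongs to a finite set that depends only on $\Delta$. So there is $c=c(\Delta)>0$ for which the following hold.

- The maps of $F$ into the component have total weight at least $c^{v(F)}$, because $F$ is 3-colourable.
- The kernel of the $T$th power of $P_L$ is at least $c$ on the component, because walks of length $4T$ join any two of its parts.

A nonnegative unit Perron eigenvector of $P_L$ is bounded by $\sqrt T$, so $\langle1,P_L^j1\rangle\ge\|P_L\|^j/T$. Hence
$$t(H,W_1)+t(H,W_2)\ge t(H,L)\ge c^{v(F)+1}T^{-1}(1+\beta)^{N-T}\ge2$$
when $C_\Delta$ is large. So $H$ is common.

Finally, 3-colourability is NP-complete for planar graphs of maximum degree 4 [GJS]. Given such a graph, join one vertex of each component to its own vertex of a new path, and call the result $F$. Attach $\lceil C_5\rceil v(F)$ beads at an end of that path, where $C_5$ is the constant for $\Delta=5$. This is a polynomial-time reduction, and its output is connected and planar with maximum degree at most 5. ∎

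## 6. Proof of Theorem C

The construction in [KVW] uses a large complete bipartite graph to handle colourings that are far from quasirandom. We replace it by a random regular bipartite graph.

### 6.1 Random regular bipartite graphs

For $d\ge2$, put $d'=d/(d-1)$. For a matrix kernel $L$, let
$$\|L\|_{(d)}=\sup\{\langle f,Lh\rangle:\|f\|_{d'}=\|h\|_{d'}=1\}$$
be its norm as an operator from $L^{d'}$ to $L^d$. Testing on indicators gives
$$\int_{S\times S'}L\le\|L\|_{(d)}(|S||S'|)^{1-1/d}.\tag{10}$$

This norm is multiplicative under tensor products. The lower bound follows by testing on product functions. For the upper bound, apply the two operators in turn and interchange the mixed norms by Minkowski's inequality, using $d'\le d$. The use of this fact in a second moment calculation is due to Galanis, Štefankovič and Vigoda [GSV].

**Lemma 5.** *Fix $k$, $g$, $d\ge16k+9$ and a finite set $\mathcal L$ of nonzero matrix kernels. For all large $n$ there is a $k$-connected bipartite graph $B$ with $(2-o(1))n$ vertices, maximum degree at most $d$ and girth greater than $g$, such that*
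$$t(B,L)\ge e^{-o(n)}\|L\|_{(d)}^{dn}\qquad\text{for all }L\in\mathcal L.$$

*Proof.* Let $G$ be the multigraph formed by $d$ independent uniformly random perfect matchings between two sets of size $n$. Put $s=\lceil\log^2n\rceil$.

*Densities.* Let $L$ have $T$ parts. Split $[T]^n$ into its $n^{O(1)}$ orbits $\Omega_\alpha$ under permutations of the coordinates, and let $\mu_\alpha=|\Omega_\alpha|/T^n$. Put
$$\theta_{\alpha\beta}=\langle1_{\Omega_\alpha},L^{\otimes n}1_{\Omega_\beta}\rangle(\mu_\alpha\mu_\beta)^{-1/d'}.$$
Averaging over one matching averages $L^{\otimes n}$ over $\Omega_\alpha\times\Omega_\beta$. Therefore $\mathbb E\,t(G,L)=\sum_{\alpha,\beta}\theta_{\alpha\beta}^d$.

Multiplicativity gives $\theta_{\alpha\beta}\le\|L\|_{(d)}^n$. Conversely, let $f,h\ge0$ be constant on the parts and attain $\|L\|_{(d)}$. Then $f^{\otimes n}$ and $h^{\otimes n}$ are constant on each $\Omega_\alpha$, with value at most $\mu_\alpha^{-1/d'}$. Hence $\sum\theta_{\alpha\beta}\ge\|L\|_{(d)}^n$. So the variable $Y_L=t(G,L)/\|L\|_{(d)}^{dn}$ satisfies
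$$n^{-O(1)}\le\mathbb EY_L\le n^{O(1)}.$$

Since $Y_{L\otimes L'}=Y_LY_{L'}$, the same bounds apply to $Y=\prod_{L\in\mathcal L}Y_L$ and to $Y^2$. By the Paley–Zygmund inequality, there is $C$ such that $Y\ge n^{-C}$ with probability at least $2n^{-C}$. By Markov's inequality, there is $C'$ such that all the $Y_L$ are at most $n^{C'}$ with probability at least $1-n^{-C}$. So with probability at least $n^{-C}$ we have $Y_L\ge n^{-O(1)}$ for every $L\in\mathcal L$.

*Short cycles.* Any specified $\ell\le s$ edges, each with a specified matching, are present with probability at most $(2/n)^\ell$. Take $j=\lfloor s/g\rfloor$. The expected number of families of $j$ vertex-disjoint cycles of length at most $g$, including double edges, is then $O(1)^j/j!=n^{-\omega(1)}$. So with probability $1-n^{-\omega(1)}$, some set $D$ of at most $s$ vertices meets all these cycles.

*Separators.* Suppose that removing at most $ks$ vertices leaves two sets, each of size at least $s$, with no edges between them. Take the smaller set, and let $Z$ be its larger intersection with a side of $G$. Put $a=|Z|\ge s/2$. Then
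$$a\le|N(Z)|\le\min(a,n-a)+ks.$$
So $N(Z)$ lies in a set of size $b=a+ks\le\min\{2n/3,(2k+1)a\}$. The probability that this happens is at most
$$2\sum_{a}\binom na\binom nb\Big(\frac bn\Big)^{da}\le2\sum_a\Big(\frac bn\Big)^{da-8b}\le2\sum_{a\ge s/2}\Big(\frac23\Big)^a=n^{-\omega(1)}.$$

Fix an outcome $G$ that has the density bounds, has the set $D$, and has no such separator. Start from $G-D$. While the current graph has a vertex cut of size less than $k$, delete a smallest component left by that cut.

Suppose that the number of vertices deleted in these steps reaches $s$. When this first happens there have been at most $s$ steps. So the deleted set has at most $n+s$ vertices and at most $ks$ external neighbours in $G$, which gives a forbidden separator.

The process therefore ends with a $k$-connected graph $B$ that omits at most $2s$ vertices of $G$. Finally, $t(G,L)\le\max(1,\|L\|_\infty)^{2ds}\,t(B,L)$. ∎

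### 6.2 Colourings far from quasirandom

**Lemma 6.** *For all $q$, $r\ge3$ and $\lambda>0$ there is $\beta>0$ such that the following holds for $d\ge1/\beta$. Let $L_1,\dots,L_q$ be matrix kernels on a common partition with*
$$\sum_cL_c\le q,\qquad\int\sum_cL_c\ge q-\beta,\qquad\max_c\|L_c-1\|\ge\lambda .$$
*Then some $r$-rich component $L$ of some $L_c$ has $\|L\|_{(d)}\ge1+\beta$.*

*Proof.* Suppose not. Below, $o(1)$ is uniform as $\beta\to0$. Let $R_c$ be the union of the parts in the $r$-rich components of $L_c$. Since $d'\le d$, the norm $\|\cdot\|_{(d)}$ of a direct sum is the largest of the norms of its summands. So (10) gives
$$\int_{S\times S'}L_c\le|S||S'|+o(1)\qquad\text{for }S,S'\subseteq R_c.\tag{11}$$

For nonempty $I\subseteq[q]$, let $Q$ be the set of points that lie outside $R_c$ exactly when $c\in I$. Put $L_I=\sum_{c\in I}L_c$. Subtracting (11) for the other colours gives $\int_{S\times S'}L_I\ge|S||S'|-o(1)$ for all $S,S'\subseteq Q$.

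Let $h$ be the $q$-colour Ramsey number of $K_r$. Replacing the edges of $K_h$ by 1, one at a time, gives
$$t(K_h,L_I1_{Q\times Q})\ge|Q|^h-o(1).$$
The left side is zero. Otherwise Ramsey's theorem would give a $K_r$ in some colour $c\in I$ outside $R_c$. So $|Q|=o(1)$.

It follows that $|R_c|=1-o(1)$ for every $c$, so (11) holds for all $S,S'$. The kernels sum to $q$ up to $o(1)$ in $L^1$, so the matching lower bounds hold as well. Thus $\|L_c-1\|_\square=o(1)$ for every $c$, a contradiction. ∎

### 6.3 The construction

Let $r=\max\{3,\chi(F)\}$. From now on, *rich* means $r$-rich.

**The chain $R_m$.** There is a $k$-connected bipartite graph of girth at least $10kg$. To obtain one, take a bipartite subgraph of a graph of large girth and large average degree [Er], keeping half of the edges. Then apply Mader's theorem [Ma] that average degree $4k$ forces a $k$-connected subgraph.

On a shortest cycle of this graph, choose $2k$ *ports* at spacing $2g$. Call $k$ of them in-ports and the others out-ports. Add a chord spanning a port-free path of $g-1$ edges on the cycle. The resulting *block* is bipartite, with all its ports in one class and at mutual distances greater than $g$. It has exactly one cycle of length at most $g$, a $g$-cycle that avoids the ports.

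Let $R_m$ consist of $m$ blocks, with the out-ports of each matched to the in-ports of the next. It is bipartite and $k$-connected.

**The graph $A_m$.** Properly colour $F$ with colours $1,\dots,\chi(F)$, and $R_m$ with colours 1 and 2. Join each vertex of $F$ to $k$ vertices of $R_m$ whose colour differs from its own. For large $m$, all these vertices of $R_m$ can be chosen at mutual distances greater than $g$.

The resulting graph $A_m$ is $k$-connected and $r$-colourable. It has $O(m)$ vertices, and its maximum degree is bounded by some $\Delta_0$ independent of $m$. The pair $(A_m,V(F))$ is admissible, with $N=m$.

**Constants.** We choose them in the following order.

1. Take $\lambda_1\le1/(16q^2)$ so small that every kernel $0\le W\le q$ with $\|W-1\|\le3\lambda_1$ has $t(K_r,W)>0$, and satisfies Corollary 3(a) for $A_m$ for all large $m$.
2. Take $\beta$ from Lemma 6 with $\lambda=\lambda_1/2$, and an integer $d\ge\max\{1/\beta,16k+9,\Delta_0\}$.
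3. Put $\varepsilon_1=\min\{\beta/q,\lambda_1/2\}$. Let $\mathcal L_1$ be the set of rich components of members of $\mathcal L(q,d+1,\varepsilon_1)$. There is $c_1>0$ such that $t(A_m,L)\ge c_1^m$ for all $L\in\mathcal L_1$.
4. Take $\gamma>0$ so small that $c_1^\gamma(1+\beta)^d>1$, and that $e(A_m)\le n$ for $m=\lceil\gamma n\rceil$ and all large $n$.
5. Let $\lambda_2<\lambda_1$ be a radius given by Corollary 3 for maximum degree $d+1$ and proportion $\gamma/4$.
6. Put
$$\zeta=\min\Big\{\frac{\lambda_2}{16q},\ \frac\gamma2\Big(\frac{\lambda_2}{16}\Big)^g\Big\},\qquad\eta=\frac\zeta{16dq}.$$
Let $\mathcal L_2$ be the set of rich components of members of $\mathcal L(q,d+1,\eta/2)$.

Put $\mathcal L=\mathcal L_1\cup\mathcal L_2$. For large $n$, let $A=A_{\lceil\gamma n\rceil}$, and take $B$ from Lemma 5.

**Joining $A$ to $B$.** Let $L^*=\bigotimes_{L\in\mathcal L}L$, with $T$ parts say. Choose $kT$ vertices in one class of $B$, at mutual distances greater than $g$. Every map from $V(B)$ to the parts is constant on some $k$ of these vertices. So there is a $k$-set $Q_B$ such that the maps sending $Q_B$ to one particular part carry a fraction $\Omega(1)$ of $t(B,L^*)$. Projecting to the factors, the same set $Q_B$ has this property for every $L\in\mathcal L$. Choose $Q_A$ for $A$ in the same way, inside one class of its chain.

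Form $H$ from $A$, $B$ and a new chain $R_{2T}$. Match $Q_A$ to the in-ports of its first block, and $Q_B$ to the out-ports of its last block. The new chain, with these two matchings, can be mapped along any walk of length $2T+1$. Such walks join any two parts of a rich component. Hence
$$t(H,L)\ge\Omega(1)\,t(A,L)\,t(B,L)\ge e^{-o(n)}\,t(A,L)\,\|L\|_{(d)}^{dn}\qquad(L\in\mathcal L).\tag{12}$$

The graph $H$ is $k$-connected, contains $F$ as an induced subgraph, and has chromatic number $\max\{2,\chi(F)\}$. Its only cycles of length at most $g$ are those in $F$ and the one in each block. Thus $(H,V(F))$ is admissible, with maximum degree at most $d+1$ and $N\ge\gamma v(H)/4$.

### 6.4 The graph $H$ is $q$-common

Take a $q$-colouring, and let $\lambda=\max_c\|W_c-1\|$. All error terms below are uniform in the colouring, because $\mathcal L$ is finite.

**Case 1: $\lambda\le\lambda_2$.** Corollary 3(b) applies.

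**Case 2: $\lambda\ge\lambda_1$.** Apply Lemma 4 with $\varepsilon_1$, and then Lemma 6. This gives a colour $c$ and a component $L\in\mathcal L_1$ of $L_c$ with $\|L\|_{(d)}\ge1+\beta$. By (12), for large $n$,
$$t(H,W_c)\ge e^{-o(n)}\big(c_1^\gamma(1+\beta)^d\big)^n\ge q .$$

**Case 3: $\lambda_2<\lambda<\lambda_1$.** Apply Lemma 4 with $\varepsilon=\eta/2$, and fix any colour $c$. Then $\|L_c-1\|\le2\lambda_1$.

A point of $L_c$-degree at least $1/2$ has a neighbourhood of measure at least $1/(2q)$. Any two sets of this measure are joined by an edge, since $1/(4q^2)>2\lambda_1$. So all these points lie in one component $L$. By Chebyshev's inequality, this component has measure $1-s$ with $s\le16\lambda_1^2$.

Put $p=p(L)$. Then
$$\|L_c-L\|\le qs\le\lambda_1,\qquad0\le p(L_c)-p\le qs^2 .$$
In particular $\|L-1\|\le3\lambda_1$, so $L$ is rich and $L\in\mathcal L_2$. By (10), $\|L\|_{(d)}\ge p/(1-s)\ge pe^s$.

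Combine (12) with Corollary 3(a) for $A$. Using $\log p\ge\log p(L_c)-2qs^2$, $e(A)\le n$ and $qs\le1/8$, we obtain
$$\log t(H,W_c)\ge(e(A)+dn)\log p(L_c)+\frac{dns}2+\frac{\gamma n}2\|L/p-1\|^g-o(n).\tag{13}$$

If some colour has $p(W_c)\ge1+\eta$, then $p(L_c)\ge1+\eta/2$. The right side of (13) is then $\Omega(n)$.

Otherwise $|p(L_c)-1|\le2q\eta$ for every $c$. So the first term in (13) is at least $-8dq\eta n=-\zeta n/2$. Choose $c$ with $\|W_c-1\|>\lambda_2$, so that $\|L_c-1\|\ge\lambda_2/2$. If $s\ge\lambda_2/(8q)$, the second term is at least $\zeta n$. If not, then
$$\|L-p\|\ge\lambda_2/2-2qs-2q\eta\ge\lambda_2/8,$$
and the third term is at least $\zeta n$. In both cases the right side of (13) is at least $\zeta n/2-o(n)$.

So for large $n$, some colour has $t(H,W_c)\ge q$. This completes the proof of Theorem C. ∎
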